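\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\ch}{ch}
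\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}

\title[Manifolds with two projective bundle structures]{Lines on manifolds with two projective bundle structures and the classification of roofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Manifolds of Picard number two with two projective bundle structures arise in the study of flops and of $\C^*$-actions. They have been classified under restrictions on the dimensions or under a uniformity assumption. We classify them without restriction: except for one manifold of dimension 7, the projectivized Ottaviani bundle, they are rational homogeneous. In particular, Kanemitsu's list of roofs is complete.
\end{abstract}

\section{Introduction}\label{s.1}
Varieties are defined over $\C$, manifolds are connected and projective, and cohomology has complex coefficients. For a vector bundle $E$, we write $\BP E$ for the bundle of lines in its fibers. A {\em $\BP^r$-fibration} is a smooth morphism of manifolds with fibers $\BP^r$. It need not come from a vector bundle. Our subject is the following structure.

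\begin{definition}\label{d.double}
A {\em double bundle of type $(r,s)$}, where $r,s\geq 1$, is a diagram
$$Y \stackrel{q}{\longleftarrow} Z \stackrel{p}{\longrightarrow} X$$
in which $p$ is a $\BP^r$-fibration, $q$ is a $\BP^s$-fibration, and no curve is contracted by both. It is {\em primitive} if $Z$ has Picard number two.
\end{definition}

\begin{example}\label{e.homogeneous}
The rational homogeneous primitive double bundles can be read off from Dynkin diagrams. They are $\BP^r\times\BP^s$ and the following, where we give the marked nodes in Bourbaki's numbering and the type up to order.
$$\begin{array}{ll|ll}
A_n(1,n) & (n-1,n-1) & C_n(i,i+1) & (i,2n-2i-1)\\
A_n(i,i+1) & (i,n-i) & D_n(n-1,n) & (n-1,n-1)\\
B_n(n-1,n) & (n-1,1) & F_4(2,3) & (2,2)\\
B_3(1,3) & (3,2) & G_2(1,2) & (1,1)
\end{array}$$
\end{example}

\begin{example}\label{e.Ottaviani}
The planes on the smooth quadric $Q^5$ are parameterized by $Q^6$, and $B_3(1,3)$ is their universal family. The planes through a point form a linear $\BP^3\subset Q^6$. Thus the inverse image $Z^{\dagger}\subset B_3(1,3)$ of a smooth hyperplane section of $Q^6$ is a primitive double bundle of type $(2,2)$ and dimension 7. The group ${\rm Spin}_7$ permutes the smooth hyperplane sections transitively, so $Z^{\dagger}$ is unique. It is the projectivization of the rank 3 bundle on $Q^5$ found by Ottaviani \cite{Ot}, and it is not homogeneous \cite{Ka19}.
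\end{example}

The problem of classifying primitive double bundles goes back to Sato \cite{Sa}, who solved it when $X$ and $Y$ are projective spaces. The type $(1,1)$ was settled by Mu\~noz, Occhetta and Sol\'a Conde \cite{MOS} and by Watanabe \cite{Wa}. Kanemitsu \cite{Ka19, Ka22} obtained classifications in small dimensions. The closest earlier result is due to Occhetta, Romano and Sol\'a Conde \cite{ORS}. They proved homogeneity when each of the two bundles has constant splitting type on the lines in the fibers of the other. This assumption fails for $Z^{\dagger}$. We solve the problem in general.

\begin{theorem}\label{t.main}
A primitive double bundle is either rational homogeneous, hence one of those in Example \ref{e.homogeneous}, or isomorphic to $Z^{\dagger}$.
\end{theorem}

One consequence concerns birational geometry. Following D. Li \cite{Li}, a $K$-equivalent birational map of manifolds is called {\em simple} if it is resolved by one blow-up with smooth center on each side. Kanemitsu \cite{Ka22} showed that the exceptional divisor of such a map is a smooth family of {\em roofs}, which are primitive double bundles with $r=s$. He gave eight series of examples, and the classification of roofs has been open since. Putting $r=s$ in Theorem \ref{t.main} returns exactly his examples.

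\begin{corollary}\label{c.roof}
Every roof is one of $\BP^r\times\BP^r$, $A_{r+1}(1,r+1)$, $A_{2r}(r,r+1)$, $C_{(3r+1)/2}(r,r+1)$ with $r$ odd, $D_{r+1}(r,r+1)$, $F_4(2,3)$, $G_2(1,2)$ and $Z^{\dagger}$.
\end{corollary}

Theorem \ref{t.main} also determines the bases of the smooth drums of \cite{ORSW}, which describe manifolds of Picard number one with a $\C^*$-action of bandwidth one.

We now describe the method and the plan of the paper. One step parallels an idea of Hwang and Li \cite{HL}. They regard a family of lines on a contact manifold as a double fibration, and compute the splitting type of one relative tangent bundle on the fibers of the other projection. A tensor which then lies in a trivial bundle, in their case a cubic form, must be constant along the lines. In a double bundle a similar principle is available in two directions, and whatever is constant in both is constant on $Z$. Section \ref{s.lines} sets this up for bundles, Levi tensors and cohomology classes.

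The difficulty is that the splitting types are not known beforehand. Section \ref{s.degree} bounds their degrees by deforming the cohomology ring to a finite scheme, which plays the part of a Weyl group orbit. Section \ref{s.quadric} treats the case where some splitting type has a trivial factor, using the space of lines through a point of $X$. Section \ref{s.noquadric} treats the remaining case, whose hardest part is reduced to Section \ref{s.quadric} by means of a second double bundle. As in \cite{ORS}, homogeneity is finally obtained from the characterization of complete flag manifolds in \cite{OSWW, OSW}.

\section{Lines on double bundles}\label{s.lines}

\begin{definition}\label{d.lines}
In Definition \ref{d.double}, put $\sV:={\rm Ker}({\rm d}p)$ and $\sF:={\rm Ker}({\rm d}q)$.
\begin{itemize}
\item[(i)] A {\em $p$-line} $\ell_p$ is a line in a fiber of $p$. A {\em $q$-line} $\ell_q$ is a line in a fiber of $q$. We set
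$$c:=-\deg\sV|_{\ell_q},\qquad c':=-\deg\sF|_{\ell_p}.$$
\item[(ii)] A {\em quadric} is a morphism $\BP^1\times\BP^1\to Z$, up to reparameterization of the factors, which maps the members of one ruling isomorphically to $p$-lines and those of the other to $q$-lines. These lines are said to {\em lie on} the quadric.
\item[(iii)] Two points of $Z$ are {\em equivalent} if a chain of $p$-lines and $q$-lines joins them.
\end{itemize}
\end{definition}

Each statement below has a counterpart with $p$ and $q$ exchanged.

\begin{lemma}\label{l.split}
Let $\ell$ be a $q$-line.
\begin{itemize}
\item[(i)] The bundle $\sV|_{\ell}$ has no summand of positive degree, and $\ell\times_XZ\cong\BP(\sO\oplus\sV|_{\ell})$. In particular, $c\geq0$.
\item[(ii)] The quadrics having $\ell$ as a ruling correspond bijectively to the points of $\BP H^0(\ell,\sV)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\ell\times_XZ=\BP\sS$, twisted so that the tautological section is given by $\sO\subset\sS$. Then $\sS/\sO\cong\sV|_{\ell}$. A section given by a subbundle $\sO(j)$ has class $\ell-j\ell_p$. An ample class of $Y$ is nonnegative on it, so $j\leq0$. Thus $\sS$ has no positive summand and $\sO$ splits off. The quadrics in (ii) are the projectivizations of the trivial subbundles of rank two in $\sS$ which contain $\sO$.
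\end{proof}

\begin{lemma}\label{l.common}
\begin{itemize}
\item[(i)] A general equivalence class in a double bundle is a primitive double bundle of the same type.
\item[(ii)] If $Z$ is primitive, then all its points are equivalent, $b_2(Z)=2$, and
$$p^*H^j(X)\cap q^*H^j(Y)=0\quad\mbox{for all } j>0.$$
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that all points are equivalent. Start from a point $f_0:Z_0\to Z$. Define $Z_{i+1}$ alternately as $Z_i\times_XZ$ and $Z_i\times_YZ$, with $f_{i+1}$ the projection to $Z$. If $\alpha\in H^j(Z)$, $j>0$, comes from both $X$ and $Y$, then $f_i^*\alpha=0$ for all $i$ by induction. Some $f_i$ is surjective, so $\alpha=0$. A class in $H^2(Z)$ of degree zero on $\ell_p$ and $\ell_q$ comes from both $X$ and $Y$. Hence $b_2(Z)=2$ and $Z$ is primitive.

In general, there is a proper morphism $Z^o\to T$, defined on a dense open subset, whose fibers are equivalence classes \cite[IV.4.16]{Ko}. Its general fiber is smooth and is a union of fibers of $p$, and also of $q$. This gives (i). If $\dim T>0$, a divisor on $T$ yields a nonzero effective divisor on $Z$ of degree zero on $\ell_p$ and $\ell_q$. This is impossible for Picard number two, which gives (ii).
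\end{proof}

\begin{notation}\label{n.hk}
When $Z$ is primitive, let $h\in H^2(X)$ and $k\in H^2(Y)$ be the ample rational classes with $h\cdot\ell_q=k\cdot\ell_p=1$. We omit pull-backs from the notation. Then
\begin{equation}\label{e.c1}
\begin{array}{ll}
c_1(\sV)=(r+1)k-ch, & -K_X=(s+1+c)h,\\
c_1(\sF)=(s+1)h-c'k, & -K_Y=(r+1+c')k.
\end{array}
\end{equation}
By the Leray--Hirsch theorem, $H^*(Z)$ is free over $H^*(X)$ with basis $1,k,\ldots,k^r$, and
\begin{equation}\label{e.Groth}
k^{r+1}-e_1k^r+\cdots+(-1)^{r+1}e_{r+1}=0,\qquad e_i\in H^{2i}(X).
\end{equation}
The Chern classes of $\sV$ are the elementary symmetric functions of $k-\varepsilon_0,\ldots,k-\varepsilon_r$, where the $\varepsilon_i$ are the formal roots of (\ref{e.Groth}). This is standard for projectivized vector bundles, and the general case follows after pulling back by $p$. In particular, $e_1=ch$. We write $e_i'\in H^{2i}(Y)$ for the analogous classes.
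\end{notation}

The next lemma is an analogue of the constancy principle of \cite{HL} for tensors.

\begin{lemma}\label{l.descent}
Let $\sG$ be a vector bundle on $Z$ whose restriction to every $q$-line is $\sO(j)^{\oplus m}$. Then $\BP\sG$ and the complete flag bundle $\Fl(\sG)$ are pull-backs of bundles over $Y$. If $\sG$ has a nondegenerate skew form with values in a line bundle, the same holds for the bundle of complete isotropic flags.
\end{lemma}

\begin{proof}
A bundle on a projective space which is trivial on all lines is trivial \cite[Theorem I.3.2.1]{OSS}. So $\End(\sG)$ is trivial on the fibers of $q$. Its multiplication, and the adjoint involution of the skew form, are sections of bundles trivial on these fibers. They are therefore constant along the fibers and descend to $Y$. The bundles in the statement are determined by these data.
\end{proof}

We collect the characterization theorems that we need.

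\begin{theorem}\label{t.known}
Let $M$ be a manifold of dimension $n$.
\begin{itemize}
\item[(i)] {\rm (\cite{CMS})} If $M$ is uniruled and $-K_M\cdot C\geq n+1$ for every rational curve $C$, then $M\cong\BP^n$.
\item[(ii)] {\rm (\cite{KO})} Suppose $-K_M=jL$ with $L$ an ample line bundle. Then $j\leq n+1$. If $j=n+1$, then $(M,L)\cong(\BP^n,\sO(1))$. If $j=n$, then $(M,L)\cong(Q^n,\sO(1))$.
\item[(iii)] {\rm (\cite{Sa})} A double bundle in which $X$ and $Y$ are projective spaces is $\BP^r\times\BP^s$ or $A_{r+1}(1,r+1)$.
\item[(iv)] {\rm (\cite{OSWW}, \cite[Theorem A.1]{OSW})} If $M$ has Picard number $\rho$ and has $\rho$ $\BP^1$-fibrations with numerically independent fibers, then $M$ is a complete flag manifold $G/B$.
\end{itemize}
\end{theorem}

In (iv), the action of $G$ descends along any morphism $M\to Z$ with connected fibers onto a manifold, so such a $Z$ is rational homogeneous. We also use the following consequence of the Khovanskii--Teissier inequalities \cite[Section 1.6]{La}:
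\begin{equation}\label{e.KT}
\mbox{for nef classes $\alpha,\beta$ on $M$, the $j$ with $\alpha^j\beta^{n-j}>0$ form an interval.}
\end{equation}

\section{From the cohomology ring to a bound on the degrees}\label{s.degree}

In this section $Z$ is a primitive double bundle.

\begin{notation}\label{n.A}
Let $A$ be the graded ring with $A^i=H^{2i}(Z)$, and let $A_X,A_Y\subset A$ be the analogous rings of $X$ and $Y$. Write $A=B/I$ with $B=\C[x_1,\ldots,x_m]$ a graded polynomial ring and $I\subset\fm^2$, where $\fm=(x_1,\ldots,x_m)$. Such a minimal presentation is unique up to isomorphism. Since $B^1=A^1$, we regard $h$ and $k$ as elements of $B$.
\end{notation}

\begin{lemma}\label{l.BX}
There is a graded subalgebra $B_X\subset B$ mapping onto $A_X$ such that $B$ is free over $B_X$ with basis $1,k,\ldots,k^r$. The element $k$ satisfies a monic equation $k^{r+1}-chk^r+\cdots=0$ over $B_X$, and $I$ is generated by $I\cap B_X$.
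\end{lemma}

\begin{proof}
Choose minimal homogeneous generators of $A_X$. If $e_{r+1}$ is indecomposable in $A_X$, include it among them and then discard it. Call the remaining ones $y_1,\ldots,y_l$. The linear part of (\ref{e.Groth}) is $\pm e_{r+1}$, so $k,y_1,\ldots,y_l$ are minimal generators of $A$. Thus we may take $B=\C[k,y_1,\ldots,y_l]$. Lift $e_1,\ldots,e_r$ to $\tilde e_i\in\C[y_1,\ldots,y_l]$, and put
$$y:=k^{r+1}-\tilde e_1k^r+\cdots+(-1)^r\tilde e_rk,\qquad B_X:=\C[y_1,\ldots,y_l,y].$$
Then $B$ is free over $B_X$ as stated, and $y$ maps to $\pm e_{r+1}$. The last assertion holds because $1,k,\ldots,k^r$ is also a basis of $A$ over $A_X$.
\end{proof}

\begin{definition}\label{d.invariant}
Fix $B_X$ as in Lemma \ref{l.BX}, and likewise $B_Y$. A homogeneous ideal $J\subset B$ is {\em invariant} if it is generated by $J\cap B_X$ and also by $J\cap B_Y$. In this case $B/J$ is free over the images of $B_X$ and of $B_Y$, with the same bases. Invariant ideals of $B/J$ are defined in the same way. The elements of lowest degree in a nonzero invariant ideal lie in both subalgebras.
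\end{definition}

\begin{proposition}\label{p.ci}
The ideal $I$ is generated by a homogeneous regular sequence $f_1,\ldots,f_m$ with the following properties. The ideal $J=(f_1,\ldots,f_{m-1})$ is invariant, and the class of $f_m$ in $B/J$ lies in the images of both $B_X$ and $B_Y$.
\end{proposition}

\begin{proof}
By Lemma \ref{l.common} (ii), the only invariant ideals of $A$ are $0$ and $A$. Put $I_X=I\cap B_X$. By flatness, $I/I^2=(I_X/I_X^2)\otimes_{A_X}A$, and similarly for $Y$. Fitting ideals commute with base change, so those of $I/I^2$ are invariant. Each of them is thus $0$ or $A$, which means that $I/I^2$ is free over $A$. In a regular local ring, a proper ideal with free conormal module is generated by a regular sequence, by the theorem of Ferrand and Vasconcelos \cite[Theorem 19.9]{Ma}. As $A$ is Artinian, every minimal homogeneous system of generators of $I$ is a regular sequence of length $m$.

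Let $d$ be the largest degree of these generators. The ideal $J'$ generated by the elements of $I$ of degree less than $d$ is invariant. The invariant ideal $I/J'$ is generated by its part of lowest degree $d$, and this part lies in both subalgebras of $B/J'$. Now take minimal generators of $J'$, followed by lifts of a basis of this part.
\end{proof}

The following is the analogue of the condition that a Cartan matrix of rank two be of finite type.

\begin{theorem}\label{t.degree}
A primitive double bundle satisfies $cc'<(r+1)(s+1)$. In particular, $c\leq r$ or $c'\leq s$.
\end{theorem}

\begin{proof}
With the notation of Proposition \ref{p.ci}, put $R:=B/(J,f_m-1)$. Let $R_X$ and $R_Y$ be the images of $B_X$ and $B_Y$. Then $R$ is free over $R_X$ with basis $1,\ldots,k^r$, and similarly over $R_Y$. Filter these rings by degree. Since $f_m$ is not a zero divisor modulo $J$, their associated graded rings are $A$, $A_X$ and $A_Y$. The leading form of an element of $R_X\cap R_Y$ lies in $A_X\cap A_Y=\C$. Hence $R_X\cap R_Y=\C$.

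Let $\Omega,\Omega_X,\Omega_Y$ be the nonempty finite sets of maximal ideals of $R,R_X,R_Y$. We claim that $\Omega\subset\C^m$ has at least two points. The $d$-th roots of unity, $d=\deg f_m$, act on $\Omega$ through the grading. If $\Omega$ were a single point, all variables of degree less than $d$ would vanish there. But $f_m\in\fm^2$ involves only such variables, while $f_m=1$ on $\Omega$. This proves the claim.

If both $\Omega\to\Omega_X$ and $\Omega\to\Omega_Y$ were bijective, all idempotents of $R$ would lie in $R_X\cap R_Y$, contradicting the claim. By symmetry, assume that some fiber of $\Omega\to\Omega_X$ has two points. As $R=R_X[k]$, the function $k$ is not constant on this fiber.

Give each point of $\Omega$ the length of its local ring as weight, and let $\|\cdot\|$ be the resulting Hermitian norm on functions. By flatness, the weights on a fiber of $\Omega\to\Omega_X$ are proportional to the multiplicities of the roots of the equation of $k$. The mean of $k$ on the fiber is therefore $\frac{c}{r+1}h$. Thus $\frac{c}{r+1}h$ is the orthogonal projection of $k$ to the functions on $\Omega_X$, and it differs from $k$. In the same way, $\frac{c'}{s+1}k$ is an orthogonal projection of $h$. We obtain
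$$\frac{c}{r+1}\|h\|<\|k\|,\qquad \frac{c'}{s+1}\|k\|\leq\|h\|,$$
and the theorem follows.
\end{proof}

\begin{proposition}\label{p.integral}
The classes $h$ and $k$ have integral degree on every rational curve. If $c\leq r$, every morphism $\BP^1\to X$ of $h$-degree one lifts to a $q$-line.
\end{proposition}

\begin{proof}
The lifts to $Z$ of a morphism $\BP^1\to X$ are the sections of a bundle $\BP\sS$ over $\BP^1$. Their classes differ by integral multiples of $\ell_p$. The lift given by a summand of $\sS$ of largest degree has $\deg\sV\leq0$.

Let $f:\BP^1\to Z$ be a morphism. If $\deg f^*\sV>0$, replace $f$ by such a lift of $p\circ f$. This keeps the $h$-degree and lowers the $k$-degree by a positive integer. Proceed similarly if $\deg f^*\sF>0$. Both degrees remain nonnegative, so we arrive at a morphism with $\deg f^*\sV\leq0$ and $\deg f^*\sF\leq0$. By (\ref{e.c1}) and Theorem \ref{t.degree}, both of its degrees vanish. This proves the first assertion. For the second, a lift with $\deg\sV\leq0$ has $k$-degree at most $c/(r+1)<1$, hence zero.
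\end{proof}

\section{From lines lying on quadrics to flag manifolds and the Ottaviani bundle}\label{s.quadric}

In this section $Z$ is a primitive double bundle which has a quadric and satisfies $c\leq r$. By Lemma \ref{l.split}, the maximum $\nu$ of $h^0(\ell,\sV)$ over all $q$-lines $\ell$ is positive.

\begin{definition}\label{d.K}
A {\em line in $X$} is a morphism $\BP^1\to X$ of $h$-degree one. By Proposition \ref{p.integral}, it is birational onto its image, it cannot degenerate to a reducible or multiple cycle, and it lifts to a $q$-line. Since $TZ$ is nef on $q$-lines, all lines in $X$ are free.

Fix $x\in X$. By \cite[Chapter II]{Ko}, the lines sending $0$ to $x$, modulo ${\rm Aut}(\BP^1,0)$, form a smooth projective variety $\sK=\sK_x$ of dimension $s+c-1$. It has a universal $\BP^1$-bundle $\pi:\sU\to\sK$, with a section $\sigma$ contracted to $x$ by the evaluation map $\sU\to X$. Let $\xi$ be the first Chern class of the conormal bundle of $\sigma$.

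Write $p^{-1}(x)=\BP^r$, with hyperplane class $\eta$. The manifold $W:=\BP(\sF|_{\BP^r})$ parameterizes $q$-lines with a marked point in $\BP^r$. There is a natural surjection $\psi:W\to\sK$, so $\sK$ is irreducible. The class $\xi$ pulls back to the relative $\sO(1)$ of $W$.
\end{definition}

\begin{proposition}\label{p.W}
There are a vector bundle $\sA$ of rank $c$ on $\sK$ and a homomorphism $\phi:\sO^{\oplus(r+1)}\to\sA$ such that $W\subset\sK\times\BP^r$ is the zero scheme of $\sO(-\eta)\to\sA$. At the image of a pointed $q$-line $\ell$, the kernel of $\phi$ is $H^0(\ell,\sO\oplus\sV)$ and the cokernel is $H^1(\ell,\sV)$. In $H^*(W)$ we have
\begin{equation}\label{e.ch}
\ch(T\sK)+1=\ch(\sA)\,e^{\eta}+\ch(\sF)\,e^{\xi}.
\end{equation}
\end{proposition}

\begin{proof}
The fibration $\sU\times_XZ\to\sU$ is trivial along $\sigma$. The Brauer group of $\sU$ is that of $\sK$, so this fibration is $\BP\sS$ for a vector bundle $\sS$. Twist $\sS$ so that it is trivial along $\sigma$ and restricts to $\sO\oplus\sV|_{\ell}$ on the fibers of $\pi$, as in Lemma \ref{l.split}. Then $\sS(-\sigma)$ has no sections on the fibers, and $\sA:=R^1\pi_*\sS(-\sigma)$ is locally free of rank $c$. The exact sequence
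$$0\to\pi_*\sS\to\sO^{\oplus(r+1)}\stackrel{\phi}{\longrightarrow}\sA\to R^1\pi_*\sS\to0$$
remains valid after any base change. A nonzero section of $\sS$ on a fiber vanishes nowhere, so it defines a lift of the line to a $q$-line. Hence the zero scheme represents the same functor as $W$.

As $W$ is smooth of codimension $c$, its normal bundle is $\sA(\eta)$. The relative tangent bundle of $W\to\BP^r$ is $\sF(\xi)/\sO$. Computing $\ch(TW)$ in these two ways gives (\ref{e.ch}).
\end{proof}

The fiber of $\psi$ through $\ell$ is thus a linear space of dimension $h^0(\ell,\sV)\geq r-c$.

\begin{lemma}\label{l.a}
We have $c=c'$. Suppose that $c>0$, and choose $x$ such that $\psi$ is not finite. Then $r,s\geq2$ and $\Pic\sK=\Z\xi$. Writing $c_1(\sA)=a\xi$, we have $-K_{\sK}=(s+a)\xi$, and there is a number $u$ such that
\begin{equation}\label{e.H4}
u\eta^2-(c-a)\xi\eta\in\psi^*H^4(\sK).
\end{equation}
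\end{lemma}

\begin{proof}
The part of degree one in (\ref{e.ch}) is $-K_{\sK}=c_1(\sA)+s\xi+(c-c')\eta$. Restriction to a curve in a fiber of $\psi$ gives $c=c'$. If $c>0$, some $\sV|_{\ell}$ has a trivial and a negative summand, so $r\geq2$. If $s=1$, then $\psi$ contracts $W=\BP^r$ to a point, whereas $\dim\sK=c>0$. So $s\geq2$ and $\Pic W=\Z\xi\oplus\Z\eta$. As $\psi$ has connected fibers and is not finite, $\Pic\sK=\Z\xi$. The part of degree two in (\ref{e.ch}) gives (\ref{e.H4}).
\end{proof}

\begin{lemma}\label{l.projective}
If $c=0$, or if $a=c$ in Lemma \ref{l.a}, then $Z$ is rational homogeneous and $c\leq1$.
\end{lemma}

\begin{proof}
Put $n=s+c$. We have $(\sK,\xi)\cong(\BP^{n-1},\sO(1))$. For $c=0$ this holds because $W=\sK\times\BP^r$, and otherwise by Theorem \ref{t.known} (ii). Contracting $\sigma$ turns the evaluation map into a finite morphism $\BP^n\to X$ under which lines go to lines. Let $x'$ be the image of $w\in\BP^n$. The lines through $w$ define a finite morphism $\BP^{n-1}\to\sK_{x'}$, which is surjective for dimension reasons. So the image of $\BP^n$ contains every line that meets it. By Lemma \ref{l.common} it equals $X$.

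Hence $\dim X=s+c$ and $\dim Y=r+c=r+c'$. By (\ref{e.c1}), Proposition \ref{p.integral} and Theorem \ref{t.known} (i), both $X$ and $Y$ are projective spaces. Now apply Theorem \ref{t.known} (iii).
\end{proof}

\begin{proposition}\label{p.nu2}
If $\nu\geq2$, then $Z$ is rational homogeneous and $c\leq1$.
\end{proposition}

\begin{proof}
We may assume that $c>0$. Choose $x$ such that a fiber of $\psi$ contains a plane. Restricting (\ref{e.H4}) to this plane gives $u=0$.

There is a curve in $\sK$ over which the fibers of $\psi$ have positive dimension. This is clear for $c<r$. For $c=r$, the degeneracy locus of $\phi$ is nonempty of codimension at most two, and $\dim\sK\geq3$. Take a surface in $W$ which maps onto such a curve. On it, $\xi\eta$ is positive and $\psi^*H^4(\sK)$ vanishes. So (\ref{e.H4}) gives $a=c$, and Lemma \ref{l.projective} applies.
\end{proof}

For the case $\nu=1$ we need two lemmata.

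\begin{lemma}\label{l.chF}
Let $\Sigma\subset\sK$ be a submanifold along which $\phi$ has a kernel $\sN$ of rank two and a cokernel $\sM$ of rank $\epsilon\leq1$. Assume that $c_1(\sN)=-\xi$ and $c_1(\sM)=0$ in $H^2(\Sigma)$, and that $\BP\sN\to\BP^r$ is surjective. Then on $\BP^r$,
$$\ch(\sF)=(r+1+\epsilon)e^{-\eta}-e^{-2\eta}+{\rm constant}.$$
\end{lemma}

\begin{proof}
On $\BP\sN$ the Chern roots of $\sN$ are $-\eta$ and $\eta-\xi$. Thus $\ch(\sA)=r+1+\epsilon-e^{-\eta}-e^{\eta-\xi}$. The classes $e^{\eta}+e^{\xi-\eta}$ and $e^{2\eta-\xi}+e^{\xi-2\eta}$ are symmetric in the roots, so they come from $\Sigma$. Then (\ref{e.ch}) shows that
$$\ch(\sF)-(r+1+\epsilon)e^{-\eta}+e^{-2\eta}$$
comes from $\Sigma$. It remains to see that $\eta^i$ does not come from $\Sigma$ for $1\leq i\leq r$. If it did, then $\eta^i\xi^{\dim\Sigma+1-i}$ would vanish on $\BP\sN$. But this number is positive for $i=1$ and $i=r$, hence for all these $i$ by (\ref{e.KT}).
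\end{proof}

\begin{lemma}\label{l.jump}
Let $\sG$ be a vector bundle on $\BP^j$. Let $\sG^0$ and $\sG^1$ be the direct images, with respect to the universal line, of its pull-back. These are sheaves on the Grassmannian of lines.
\begin{itemize}
\item[(i)] If $j=2$, $\sG^0=\sO(-a)$ and $\sG^1=0$, then $a\in\{0,1\}$.
\item[(ii)] If $j=3$, $\sG^0=0$ and $\sG^1$ is an invertible sheaf on an effective divisor $\Theta\subset Q^4$ of degree $a\geq1$, then $a=1$ and $\sG^1\cong\sO_{\Theta}$.
\end{itemize}
\end{lemma}

\begin{proof}
The universal line is a $\BP^{j-1}$-bundle over $\BP^j$, and $\sO(-i)$ is acyclic on its fibers for $0<i<j$. Hence $\chi(\sG^0(-i))=\chi(\sG^1(-i))$ for these $i$. In (i), this says that $\chi(\BP^2,\sO(-a-1))=0$.

In (ii), $\Theta$ is a complete intersection scheme of dimension three in $\BP^5$. By the Grothendieck--Lefschetz theorem \cite[XII.3.7]{Gr}, $\sG^1\cong\sO_{\Theta}(n)$ for some $n$. Put $g(t)=t^2(t^2-1)$, so that $12\chi(Q^4,\sO(t-2))=g(t)$. We obtain
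$$g(n)=g(n-a),\qquad g(n+1)=g(n+1-a).$$
Two distinct integers have the same value under $g$ only if they are opposite or both lie in $\{0,\pm1\}$. If $a=2n$, then $n\geq1$ and the second equation fails. If $a=2n+2$, then $n\geq0$ and the first fails. So $n-a\geq-1$ and $n+1\leq1$, which gives $n=0$ and $a=1$.
\end{proof}

\begin{proposition}\label{p.nu1}
If $\nu=1$ and $0<c<r$, then $\sV|_{\ell}\cong\sO\oplus\sO(-1)^{\oplus(r-1)}$ for all $q$-lines $\ell$, and $Z$ is rational homogeneous.
\end{proposition}

\begin{proof}
The inequality $h^0(\ell,\sV)\geq r-c$ gives $c=r-1$ and the splitting type. So for every $x$, the map $\phi$ is surjective and $W=\BP\sN$, where $\sN={\rm Ker}(\phi)$ has $c_1(\sN)=-a\xi$. The spaces $H^0(\ell,\sV)$ form a line bundle on the space of $q$-lines. On the lines through a fixed point it is $\sN/\sO$, of degree $-a$. Lemma \ref{l.jump} (i) gives $a\in\{0,1\}$. The morphism $\sK\to\Gr(2,r+1)$ defined by $\sN$ is not constant, because $W\to\BP^r$ is surjective. Thus $a=1$.

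Evaluating $H^0(\ell,\sV)$ at the marked point therefore gives a morphism $\BP\sF\to\BP\sV$ which is linear on the fibers over $Z$. It comes from a subbundle $\sF\otimes L\subset\sV$, with $L$ a line bundle. On $W$, the subbundle $\sO(-\xi)\otimes L$ is the relative tangent bundle of $\psi$, of class $2\eta-\xi$. So $L\cdot\ell_p=2$.

Put $t=r-s\geq0$. Lemma \ref{l.chF}, with $\Sigma=\sK$, shows that the total Chern class of $\sF(1)$ on $\BP^r$ is $(1-\eta)^{-1}(1+\eta)^{-t}$. If $t\geq2$, the coefficient of $\eta^{s+1}$ is
$$\sum_{i=0}^{s+1}(-1)^i\binom{t+i-1}{i},$$
which is nonzero because the terms increase strictly in absolute value. This is impossible, as $\sF$ has rank $s$ and $s+1\leq r$. Hence $t\leq1$.

Suppose $t=0$. Then $\Fl(\sV)=\Fl(\sF)$ has Picard number $r+1$. It has $r-1$ $\BP^1$-fibrations over $Z$. As a bundle of complete flags over $X$ it has one more, whose fibers map to $p$-lines. Likewise it has one whose fibers map to $q$-lines. Theorem \ref{t.known} (iv) applies.

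Suppose $t=1$. The quotient $\sV/(\sF\otimes L)$ has degree two on $p$-lines. A nowhere vanishing section of $\Omega^1_{\BP^r}(2)$ is a contact form, so $\sF\otimes L$ is a contact distribution on each fiber of $p$. Its Levi tensor is a nondegenerate skew form on $\sF$ with values in a line bundle. On a fiber of $q$, this gives $\wedge^2T\BP^s\to\sO(j)$ with $js=2(s+1)$. Hence $s=2$ and $r=3$. Now $\BP\sF=\BP(\sF\otimes L)$ has Picard number three. It is a $\BP^1$-fibration over $Z$, over the space of $q$-lines, and over the space of $p$-lines tangent to the contact distributions. Theorem \ref{t.known} (iv) applies again.
\end{proof}

There remains the case where only special $q$-lines lie on quadrics.

\begin{lemma}\label{l.blowup}
Assume that $\nu=1$ and $c=r$.
\begin{itemize}
\item[(i)] The $q$-lines lying on quadrics form a divisor $\Theta$ in the space of $q$-lines. Its relative degree over $Y$ is one.
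\item[(ii)] For every $x$, we have $a=1$, and $\psi$ is the blow-up of a submanifold $\Sigma\subset\sK$ of codimension two. The exceptional divisor $\sE$ is the pull-back of $\Theta$ and has class $\xi-\eta$.
\item[(iii)] If $s\geq3$, then for some $x$ the hypotheses of Lemma \ref{l.chF} hold for $\Sigma$, with $\epsilon=1$.
\end{itemize}
\end{lemma}

\begin{proof}
For every $x$, the map $\psi$ has linear fibers and $\dim W=\dim\sK$, so $\psi$ is birational. Since $\chi(\ell,\sV)=0$, the cohomology of $\sV$ on $q$-lines is computed locally by a square matrix. Its determinant defines $\Theta$. As $\nu=1$, its cokernel is an invertible sheaf on $\Theta$.

On $W$, this matrix can be taken to be $\sO^{\oplus(r+1)}/\sO(-\eta)\to\sA$. For $x$ as in Lemma \ref{l.a}, the pull-back $\sE$ of $\Theta$ therefore has class $a\xi-\eta$. As $\sE$ is effective, $a\geq1$, and $a$ is the relative degree of $\Theta$. It follows that $\sE$ is nonempty for every $x$, with the same $a$.

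Near a point where $\phi$ is not surjective, $W$ is given in $\sK\times\BP^1$ by one equation $t_1\phi_1+t_2\phi_2=0$. Since $W$ is smooth, ${\rm d}\phi_1$ and ${\rm d}\phi_2$ are independent along $\phi_1=\phi_2=0$. So $\psi$ is the blow-up of a smooth center $\Sigma$ of codimension two, and $\sE=\BP\sN$ for $\sN={\rm Ker}(\phi|_{\Sigma})$. Comparing Picard numbers shows that $\Sigma$ is connected.

We show that $a=1$. By Lemma \ref{l.projective}, $a\neq c$, because $c=r\geq2$. Theorem \ref{t.known} (ii) gives $a\leq c$. This settles the case $r=2$. If $s=2$, then $r\leq3$ by Theorem \ref{t.degree}. Suppose $(r,s)=(3,2)$, and let $\gamma\in\Z$ be $c_2(\sF|_{\BP^3})$. Then $\xi^4=27-6\gamma>0$ and $\xi^3\eta=9-\gamma$. As $\xi^3\cdot\sE=0$, we get $a(27-6\gamma)=9-\gamma$. With $a\geq1$ this forces $\gamma=4$ and $3a=5$. So
\begin{equation}\label{e.32}
(r,s)\neq(3,2).
\end{equation}
If $s\geq3$, take a linear $\BP^3$ in a fiber of $q$ which contains a line not in $\Theta$. Lemma \ref{l.jump} (ii) gives $a=1$. This proves (i) and (ii).

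For (iii), take a point $z$ of this $\BP^3$ and put $x=p(z)$. The members of $\Theta$ in $\BP^3$ through $z$ contain a curve. It maps injectively to $\Sigma$, and the cokernel $\sM$ has degree zero on it by Lemma \ref{l.jump} (ii). Restrict (\ref{e.H4}) to $\sE$ and push it forward to $\Sigma$. This gives $-u\,c_1(\sN)=(c-1)\xi$, with $c\geq2$. So $c_1(\sN)$ and $c_1(\sM)=\xi+c_1(\sN)$ are multiples of $\xi$. Hence $c_1(\sM)=0$ and $c_1(\sN)=-\xi$. Finally, $\sE$ meets every fiber of $W\to\BP^r$.
\end{proof}

\begin{proposition}\label{p.Ottaviani}
If $\nu=1$, $c=r$ and $s\leq r$, then $Z\cong Z^{\dagger}$.
\end{proposition}

\begin{proof}
Theorem \ref{t.degree} gives $s\geq r-1$. Suppose $s=r-1$. Then $s\geq3$ by (\ref{e.32}). By Lemmata \ref{l.blowup} and \ref{l.chF}, the total Chern class of $\sF^{\vee}$ on some fiber of $p$ is $(1+\eta)^{r+2}(1+2\eta)^{-1}$. The coefficient of $\eta^r$ is $\frac14(2r+3+(-1)^r)\neq0$, although $\sF$ has rank $r-1$. Thus $r=s=c=c'\geq2$.

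The assumptions of this section now hold also with $p$ and $q$ exchanged. By Proposition \ref{p.nu2}, $h^0(\ell_p,\sF)\leq1$ for all $p$-lines. So Lemma \ref{l.blowup} applies on both sides, and each line lies on at most one quadric.

The bundle $\sN$ defines a morphism $\Sigma\to\Gr(2,r+1)$. By Lemma \ref{l.split} (ii), it maps $\Sigma$ bijectively onto the set of $p$-lines in $p^{-1}(x)$ which lie on quadrics. As $\dim\Sigma=2r-3$, this set is a proper subset. By Lemma \ref{l.blowup} (i), it is the hyperplane section defined by a skew form $\omega$ on $\C^{r+1}$. Such a section is normal, with singular locus $\Gr(2,{\rm Ker}\,\omega)$. It is thus isomorphic to $\Sigma$, so $\dim{\rm Ker}\,\omega\leq1$. This holds for every $x$. By symmetry, the lines of $\Theta$ in each fiber of $q$ are likewise defined by a skew form of maximal rank.

The pull-back of $\Theta$ to $\BP\sF$ is defined by a section $\theta$ of $\sF^{\vee}\otimes L'$, for a line bundle $L'$. On a fiber of $q$, it is the section of $\Omega^1_{\BP^s}(2)$ given by the skew form. Together with Lemma \ref{l.blowup} (ii), this shows that $c_1(L')=2h-k$. Symmetrically, we have a section $\theta'$ of $\sV^{\vee}\otimes L$ with $c_1(L)=2k-h$.

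If $s$ is odd, $\theta$ is a contact form on every fiber of $q$. Then $c_1(\sF)=\frac{s+1}{2}c_1(L')$, and the degree on $\ell_p$ gives $s=1$, a contradiction. So $s$ is even. Then $\theta$ has exactly one zero on each fiber of $q$, and this zero is nondegenerate. The zero locus $\Gamma$ is a section of $q$, along which the derivative of $\theta$ is an isomorphism $\sF\cong\sF^{\vee}\otimes L'$. Taking $c_1$ gives $2h=sk$ on $\Gamma$.

The quadrics match the $q$-lines through a point $z$ lying on quadrics with the $p$-lines through $z$ lying on quadrics. So these two families have the same dimension. It is $s-1$ for $z\in\Gamma$ and $s-2$ otherwise. Hence $\Gamma$ is also the zero locus of $\theta'$. It is a section of $p$, and $2k=rh$ on $\Gamma$. We conclude that $r=s=2$ and that $h=k$ on $\Gamma$.

By Notation \ref{n.hk}, $c_2(\sV)=3k^2-4hk+e_2$. Therefore
$$[\Gamma]=c_2(\sV^{\vee}\otimes L)=e_2+k^2-hk-h^2.$$
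Comparing with the symmetric formula gives $e_2-2h^2=e_2'-2k^2$. Both sides vanish by Lemma \ref{l.common} (ii). Restricting (\ref{e.Groth}) to $\Gamma\cong X$ then gives $e_3=h^3$, so that
$$k^3=2hk^2-2h^2k+h^3.$$
Consequently the numbers $k^jh^{\dim Z-j}$, for $j=0,1,2,\ldots$, are proportional to $0,0,1,2,2,1,0,\ldots$. By (\ref{e.KT}) they are positive exactly for $2\leq j\leq\dim Y$. So $\dim X=\dim Y=5$. The class $h=2c_1(L')-c_1(\sF)$ comes from a line bundle on $X$, and $-K_X=5h$. Hence $X\cong Q^5$.

The fibers of $q$ are mapped to planes in $Q^5$. This gives a morphism $Y\to Q^6$, covered by a morphism $Z\to B_3(1,3)$ over $X$. The relative tangent bundle of $B_3(1,3)\to Q^6$ has degree $-2$ on the lines in the fibers over $Q^5$, and it pulls back to $\sF$. Since $c'=2$, each fiber of $p$ is embedded linearly in the corresponding $\BP^3$. So $Z$ is a smooth divisor in $B_3(1,3)$, and it is the inverse image of a smooth divisor of degree one in $Q^6$. This is $Z^{\dagger}$.
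\end{proof}

We can now state the result of this section.

\begin{theorem}\label{t.quadric}
Let $Z$ be a primitive double bundle with $c\leq r$ which has a quadric. Then $Z$ is rational homogeneous or isomorphic to $Z^{\dagger}$. If moreover $r=s\geq3$ and $c\geq2$, then $\sV|_{\ell}\cong\sO\oplus\sO(-1)^{\oplus(r-1)}$ for every $q$-line $\ell$.
\end{theorem}

\begin{proof}
If $c<r$ or $\nu\geq2$, use Lemma \ref{l.projective} and Propositions \ref{p.nu2} and \ref{p.nu1}. Otherwise $c=r$ and $\nu=1$. If $s>r$, then $c'=c<s$, and we are in the first case with $p$ and $q$ exchanged. If $s\leq r$, use Proposition \ref{p.Ottaviani}. Under the additional hypotheses, only the case of Proposition \ref{p.nu1} can occur.
\end{proof}

\section{From lines not lying on quadrics to flag manifolds}\label{s.noquadric}

In this section $Z$ is a primitive double bundle which has no quadric and satisfies $c\leq r$. By Lemma \ref{l.split}, all summands of $\sV|_{\ell_q}$ and of $\sF|_{\ell_p}$ are negative. Hence
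\begin{equation}\label{e.uniform}
c=r,\qquad \sV|_{\ell_q}\cong\sO(-1)^{\oplus r}\ \mbox{ for all }\ell_q,\qquad b:=c'-s\geq0.
\end{equation}
This is the splitting type which underlies the tensor decomposition in \cite[Section 2]{HL}. It remains to determine $\sF|_{\ell_p}$.

\begin{definition}\label{d.Z1}
Put $Z_1:=\BP\sV$. It is a $\BP^1$-fibration over the space $X_1$ of $p$-lines. By Lemma \ref{l.descent}, $Z_1=Z\times_YY_1$ for a $\BP^{r-1}$-bundle $Y_1\to Y$. Thus $Y_1\leftarrow Z_1\to X_1$ is a double bundle of type $(1,s)$. Its relative tangent bundles are the tautological subbundle of $\sV$ and the pull-back of $\sF$. Its degrees in the sense of Definition \ref{d.lines} are $1$ and $s+b$.
\end{definition}

\begin{lemma}\label{l.b1}
Assume that $b=1$ and $s\geq2$. Then there is a subbundle $\sF_1\subset\sF$ which is a contact distribution on every fiber of $q$ and restricts to $\sO(-1)^{\oplus(s-1)}$ on every $p$-line.
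\end{lemma}

\begin{proof}
On every $p$-line, $\sF^{\vee}\cong\sO(2)\oplus\sO(1)^{\oplus(s-1)}$. The summands $\sO(2)$ form a line subbundle of $\sF^{\vee}$ on $Z_1$. On a fiber $\BP^s\times\BP^{r-1}$ of $Z_1\to Y$, it is some $\sO(-i,-j)$, and then $c_s(\Omega^1_{\BP^s}(i,j))=0$. Put
$$g(t):=\frac{(t-1)^{s+1}-(-1)^{s+1}}{t},$$
and let $\zeta$ be the hyperplane class of $\BP^{r-1}$. The coefficients of $h^s$ and $h^{s-1}\zeta$ in this Chern class are $g(i)$ and $jg'(i)$. The only possible integral root of $g$ is $2$, and it is simple. So $i=2$, and $j=0$ if $r\geq2$. The line subbundle is therefore constant along the fibers of $Z_1\to Z$. Let $\sF_1$ be its annihilator. On a fiber of $q$, it is the kernel of a nowhere vanishing section of $\Omega^1_{\BP^s}(2)$.
\end{proof}

The construction in the next proof turns $G_2(1,2)$ into $Z^{\dagger}$; compare \cite{Ka19}.

\begin{proposition}\label{p.r1}
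Assume that $r=1$, $s\geq2$ and $b\geq2$. Then $\sF|_{\ell_p}\cong\sO(-2)^{\oplus s}$ for every $p$-line.
\end{proposition}

\begin{proof}
Let $S:=Z\times_XZ$, with projections $\pi_1,\pi_2$ and diagonal $\Delta\cong Z$. The normal bundle $\sV$ of $\Delta$ is $\sO(-1)$ on the fibers of $q$. So each fiber of $q\circ\pi_1:S\to Y$ is the blow-up of $\BP^{s+1}$ at a point, with exceptional divisor cut out by $\Delta$. The line bundle $\pi_1^*\sV^{\vee}\otimes\sO(\Delta)$ restricts to the pull-back of $\sO(1)$. It defines a birational morphism $\beta:S\to Z^{\sharp}$ onto a $\BP^{s+1}$-bundle $q^{\sharp}:Z^{\sharp}\to Y$.

The morphism $\beta$ contracts exactly the fibers of $q$ in $\Delta$. Hence the exchange of the factors of $S$ descends to $Z^{\sharp}$, and $q\circ\pi_2$ induces a second $\BP^{s+1}$-bundle structure $p^{\sharp}:Z^{\sharp}\to Y$. We obtain a primitive double bundle of type $(s+1,s+1)$. Put $\sV^{\sharp}:={\rm Ker}({\rm d}p^{\sharp})$.

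In coordinates, the blow-up of a point is $(t,w_1,\ldots,w_s)\mapsto(t,tw_1,\ldots,tw_s)$. Its differential is injective on $\partial_t$ and vanishes to order one along $t=0$ on each $\partial_{w_i}$. Applied to the fibers of $q\circ\pi_2$, this gives an exact sequence of vector bundles
$$0\to\pi_1^*\sV\to\beta^*\sV^{\sharp}\to\pi_2^*\sF\otimes\sO(\Delta)\to0.$$
For $z\in\ell_p$, the curve $\{z\}\times\ell_p\subset S$ is mapped to a $q^{\sharp}$-line $\ell^{\sharp}$. By Lemma \ref{l.split} (i), the sequence splits on it:
$$\sV^{\sharp}|_{\ell^{\sharp}}\cong\sO\oplus\sF|_{\ell_p}(1).$$
So $Z^{\sharp}$ has a quadric, and $\deg\sV^{\sharp}|_{\ell^{\sharp}}=-b$. Theorem \ref{t.degree} for $Z$ gives $b\leq s+1$. Thus the last assertion of Theorem \ref{t.quadric} applies to $Z^{\sharp}$, and yields $\sF|_{\ell_p}(1)\cong\sO(-1)^{\oplus s}$.
\end{proof}

\begin{proposition}\label{p.b2}
The conclusion of Proposition \ref{p.r1} holds for all $r$, provided that $s\geq2$ and $b\geq2$.
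\end{proposition}

\begin{proof}
Let $r\geq2$. By Lemma \ref{l.common} (i), a general equivalence class $Z'\subset Z_1$ is a primitive double bundle of type $(1,s)$, with degrees $1$ and $s+b$. By Proposition \ref{p.r1}, $\sF$ restricts to $\sO(-2)^{\oplus s}$ on all $p$-lines parameterized by $Z'$. So $c'=2s$. Theorem \ref{t.degree} gives $(r-1)(s-1)<2$, that is, $r=s=2$.

The only other possible splitting type is $\sO(-1)\oplus\sO(-3)$. The lines where it occurs are given locally by the vanishing of a determinant. They form a divisor in $X_1$, whose inverse image $D\subset Z_1$ is disjoint from $Z'$. So $D$ has degree zero on the fibers of $Z_1\to Y_1$. If $D$ is not empty, it contains such a fiber $\BP^2$. The summands $\sO(-1)$ then define a line subbundle of $\sF|_{\BP^2}=T\BP^2$. This is impossible, because $c_2(T\BP^2(j))=j^2+3j+3$ is never zero.
\end{proof}

\begin{theorem}\label{t.noquadric}
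A primitive double bundle with $c\leq r$ which has no quadric is rational homogeneous.
\end{theorem}

\begin{proof}
If $b=1$ and $s\geq2$, let $\Phi\to Z$ be the bundle of complete flags in $\sF_1$ which are isotropic for its Levi tensor, and put $t=(s+1)/2$. In all other cases, let $\Phi:=\Fl(\sF)$ and $t=s$. In these other cases $\sF$ restricts to a sum of line bundles of equal degree on every $p$-line. This is clear for $s=1$ or $b=0$, and is Proposition \ref{p.b2} otherwise.

The bundle $\Phi\to Y$ has as fibers the complete flag manifolds of ${\rm Sp}_{s+1}$ or ${\rm SL}_{s+1}$, and it has $t$ $\BP^1$-fibrations over $Y$. Similarly, $\Fl(\sV)$ has $r$ $\BP^1$-fibrations over $X$. By Lemma \ref{l.descent}, together with (\ref{e.uniform}) and Lemma \ref{l.b1}, we have $\Fl(\sV)=Z\times_Y\Psi_Y$ and $\Phi=Z\times_X\Phi_X$ for bundles $\Psi_Y\to Y$ and $\Phi_X\to X$. Hence
$$\widetilde Z:=\Fl(\sV)\times_Z\Phi=\Fl(\sV)\times_X\Phi_X=\Phi\times_Y\Psi_Y$$
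inherits all $r+t$ fibrations. Of these, $r+t-2$ are fibrations over $Z$, and their fibers form a basis of the curve classes contracted in $Z$. The fibers of the other two map to $p$-lines and $q$-lines. So $\widetilde Z$ has Picard number $r+t$, and the fibers are numerically independent. By Theorem \ref{t.known} (iv), $Z$ is rational homogeneous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Theorem \ref{t.degree}, we may assume that $c\leq r$, after exchanging $p$ and $q$ if necessary. If $Z$ has a quadric, apply Theorem \ref{t.quadric}. If it has none, apply Theorem \ref{t.noquadric}.
\end{proof}

\end{document}
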